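\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\EE}{\mathbf E}
\newcommand{\X}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sd}{\mathsf d}
\newcommand{\sM}{\mathsf M}
\newcommand{\ngl}{\mathfrak e}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\avg}{\operatorname*{avg}}

\title{Spatial diffusion in the stochastic acceleration problem\\ up to stretched exponential times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
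\maketitle

\begin{abstract}
We study a classical particle in a static random potential of amplitude $\sqrt\delta$, in any dimension $d\ge2$. We prove that its position is asymptotically a Brownian motion on every time scale that is large compared with the kinetic time and does not exceed $\exp(\delta^{-\alpha})$. The result covers smooth isotropic Gaussian and Poisson potentials of finite range, and holds in a typical fixed medium. Previous results did not go beyond a fixed power of $1/\delta$.
\end{abstract}

\section{Introduction}

A classical particle in a weak, time-independent random potential is expected first to forget its direction and then to diffuse in space. In the usual scaling its position and momentum obey
\begin{equation}\label{ham}
\frac{dX^\delta}{dt}=V^\delta,\qquad
\frac{dV^\delta}{dt}=-\frac1{\sqrt\delta}\nabla H\Big(\frac{X^\delta}{\delta}\Big),
\end{equation}
where $H$ is a stationary random field on $\R^d$ and $0<\delta\ll1$. The unit of time here is the kinetic time, over which the momentum turns by an angle of order one. Kesten and Papanicolaou \cite{KP} proved that for $d\ge3$ the momentum converges, on bounded time intervals, to a diffusion on a sphere. The planar case was settled by D\"urr, Goldstein and Lebowitz \cite{DGL} for Poisson potentials, and by Komorowski and Ryzhik \cite{KR1} for general mixing ones.

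The time integral of the limiting momentum is diffusive, and the question behind these theorems is whether $X^\delta$ itself is. Komorowski and Ryzhik \cite{KR2} answered it for $d\ge3$ at times $\delta^{-\alpha}$ with $\alpha$ small. All these proofs compare the particle with a Markov process and rely on its meeting mostly unexplored parts of the medium. The comparison loses a power of $\delta$ per unit time, so it cannot be continued beyond a power of $1/\delta$. The same barrier limits the results of \cite{LT,MW} on the dilute Lorentz gas. The closest work that passes it is that of Elboim, Gloria and Hern\'andez \cite{EGH} on the lattice mirror model of density $p$. They reach the time $\exp(\log^2(1/p))$ for $d\ge4$, using the tendency of a high-dimensional walk to avoid its past. For \eqref{ham} we know of no theorem, in any dimension, that covers even all polynomial times.

Here we prove that $X^\delta$ is diffusive, with the diffusivity predicted by the kinetic theory, up to the time $\exp(\delta^{-\alpha})$. This holds for every $d\ge2$, including the plane, where the path keeps crossing its past. The proof does not examine self-intersections. It uses the independence of the medium only along short, nearly straight pieces of trajectory, and Liouville's theorem carries the information obtained there to later times. There are three steps.

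First, neighbouring trajectories separate exponentially on the time scale $\delta^{2/3}$, on which caustics form \cite{KW}. We show that the flow is hyperbolic outside a set of stretched exponentially small measure. A shadowing argument that keeps track of volume then allows us to add a stretched exponentially small noise without changing the law of the path appreciably. The motion becomes Markovian in each fixed medium. Shadowing is a classical tool for small random perturbations of hyperbolic systems \cite{Ki}. We use its formulation through a right inverse of the linearized equation \cite{CLP}, together with a finite-time form of Ma\~n\'e's quasi-Anosov condition \cite{Ma}. For related problems on conservative maps see \cite{BXY,DFO}.

Second, we prove a Poincar\'e inequality. It says that a function which is nearly invariant under the flow and under the tiny noise is nearly constant on the scale of the potential, and its constant is only a power of the logarithm of the noise level. This is the main new estimate. For flows that are random in time, the passage from the two-point motion to mixing and enhanced dissipation is known \cite{DKK,BBP}. In our setting the function depends on the same frozen medium that moves it. We decouple the two with a matrix martingale inequality \cite{Tr}, used as in the sparsification of graph Laplacians \cite{KS}.

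Third, the Poincar\'e inequality gives an $H_{-1}$ bound for additive functionals, and the martingale method of Kipnis and Varadhan \cite{KV,KT} yields the Brownian limit.

The limit of infinite time at fixed $\delta$ remains open. On longer time scales the particle may meet the non-hyperbolic set, where our method gives no control. Our potentials may be unbounded, but they are otherwise more special than those of \cite{KP,KR1}, since we use isotropy and a linear structure.

Section~2 describes the medium and states the main result, Theorem~\ref{main}. Section~3 introduces the noisy dynamics and derives the consequences of the Poincar\'e inequality, Proposition~\ref{poinc}, whose proof occupies Section~4. In Section~5 we find the limit of the noisy process and remove the noise. The appendices contain the estimates for short pieces of trajectories.

\section{Preliminaries and the main result}

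\subsection{The notation}

Let $k=d-1\ge1$, and write points of $\R^d$ as $x=(s,y)\in\R\times\R^k$. The phase space $\X=\R^d\times\mathbb S^k$ carries the product metric and volume. Its points are $z=(x,\theta)$, and $o=(0,e_1)$. The Euclidean isometries, reflections included, act transitively on $\X$. We write $f\lesssim g$ when $f\le Cg$ with $C$ independent of $\delta$ and of the times and functions under consideration. The parameter $\delta$ is always sufficiently small.

\subsection{The random medium}\label{medium}

Let $\eta$ be a L\'evy white noise on $\R^d$: its values on disjoint sets are independent, and the law of $\eta(B)$ depends only on the volume $|B|$. We assume that $\E\eta(B)=0$ and $\E\eta(B)^2=|B|$, and that $\E\exp(c|\eta([0,1]^d)|)<\infty$ for some $c>0$. Let $W\not\equiv0$ be a smooth radial function with compact support. We choose the unit of length so that the support lies in $\{|x|\le1/2\}$, and set
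\[
H(x)=\int W(x-x')\,\eta(dx').
\]
Gaussian white noise gives a Gaussian potential. A compensated Poisson process gives, up to a constant, the potential $\sum_jW(x-r_j)$ of Poisson scatterers. Define
\[
\Gamma(y)=\int_\R\E[H(s,y)H(0)]\,ds,\qquad \beta=-\Delta\Gamma(0).
\]
The function $\Gamma$ is radial and vanishes for $|y|\ge1$. Its Fourier transform $|\hat W(0,\cdot)|^2$ is positive almost everywhere. In particular $\beta>0$ and $\nabla^2\Gamma(0)=-(\beta/k)I$.

For a unit cube $\square$, the L\'evy--Khintchine formula bounds an exponential moment of each derivative of $W*(1_\square\eta)$ at each point. The Sobolev and Jensen inequalities then give
\begin{equation}\label{tail}
\mathbb P\big(\|W*(1_\square\eta)\|_{C^6}>\lambda\big)\le Ce^{-c\lambda}.
\end{equation}
Hence $H_*=\sup_x|H(x)|/(1+|x|)$ has moments of all orders. By conservation of energy the solutions of \eqref{ham} are global.

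\subsection{The main result}

We work at the energy $1/2$. For $z=(x,\theta)\in\X$ let $X^\delta_z$ be the solution of \eqref{ham} with
\[
X^\delta(0)=\delta x,\qquad V^\delta(0)=\big(1-2\sqrt\delta H(x)\big)_+^{1/2}\,\theta .
\]

\begin{theorem}\label{main}
For each $d\ge2$ there is $\alpha>0$ such that the following holds for every potential of Section~\ref{medium}.

(i) For small $\delta$, all $z$, and $1\le T\le\exp(\delta^{-\alpha})$,
\[
\Big|\,\E|X^\delta_z(T)-X^\delta_z(0)|^2-\frac{4T}\beta\Big|\le C\big(\delta^\alpha T+\sqrt T\big).
\]

(ii) Let $T=T(\delta)\to\infty$ as $\delta\to0$, with $T\le\exp(\delta^{-\alpha})$. For every $z$, the process
\begin{equation}\label{resc}
T^{-1/2}\big(X^\delta_z(Tt)-X^\delta_z(0)\big),\qquad 0\le t\le1,
\end{equation}
converges in law in $C([0,1];\R^d)$ to the Brownian motion with covariance $\frac4{d\beta}\,tI$.

(iii) Let $T$ be as in (ii). Let $z$ be independent of $H$ and uniform in a ball of $\X$ of radius $r(\delta)\in[\exp(-\delta^{-\alpha}),1]$. Then the conditional law of \eqref{resc} given $H$ converges weakly, in probability, to the law of the same Brownian motion.
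\end{theorem}

\section{The noisy dynamics}

\subsection{The parameters and the modified dynamics}

Set
\[
a=\frac1{\lceil\delta^{-1/3}\rceil},\qquad N=\lceil\delta^{-3\alpha}\rceil,\qquad
T_*=e^{\sqrt N},\qquad \kappa=e^{-N^{11}},\qquad n_0=N^{12}.
\]
Finitely many powers of $N$ occur below, with exponents that depend only on $d$. We take $\alpha$ so small that each of them is at most $a^{-1/100}$. A quantity is \emph{negligible}, and is denoted by $\ngl$, if it is $O(e^{-cN})$ for some $c>0$. It remains so after multiplication by a fixed power of $T_*$ or $1/a$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

Fix a smooth $\varrho:\R\to[1/2,2]$ with bounded derivatives such that $\varrho(h)=(1-2h)^{k/2}$ near $h=0$. Put $\rho=\varrho(\sqrt\delta H)$. Let $\varphi_t$ be the flow on $\X$ of the vector field $A$ given by
\begin{equation}\label{flow}
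\dot x=\frac{\rho\,\theta}a,\qquad
\dot\theta=\frac{\nabla\rho-(\theta\cdot\nabla\rho)\theta}{ak}.
\end{equation}
This field is divergence free, so $\varphi_t$ preserves volume. In a region where $|H|\lesssim N$, the curves $\delta x(t)$ are the trajectories of \eqref{ham} of energy $1/2$, and the time in \eqref{ham} equals
\begin{equation}\label{clock}
\frac\delta a\int_0^t\rho^{(k-1)/k}\,dt'=a^2t\,(1+O(a)).
\end{equation}

A \emph{jump} is the volume-preserving map $J(x,\theta)=(x+\xi,e^\Omega\theta)$. Here $\xi\in\R^d$ and the antisymmetric matrix $\Omega$ are independent and uniform on $\{|\xi|\le\kappa\}$ and $\{\|\Omega\|\le\kappa\}$. The density of $Jz$ is at most $C\kappa^{-d-k}$, and it is at least $c\kappa^{-d-k}$ within distance $\kappa/2$ of $z$.

The \emph{noisy process} $Z_t=(x_t,\theta_t)$ follows $\varphi_t$ and makes independent jumps at the times of a Poisson process of rate $1/n_0$. In each medium it is Markov, with generator
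\[
\cL u(z)=Au(z)+n_0^{-1}E[u(Jz)-u(z)].
\]
We write $E$ or $E_z$ for the average over the jumps, $\E$ for the average over the medium, and $\EE$ for the average over both.

\subsection{Covariant fields}

A \emph{covariant field} is a bounded measurable function $u(H,z)$, with scalar, vector or matrix values, that transforms in the natural way when an isometry is applied to both $H$ and $z$. We omit $H$ from the notation. The law of $H$ is invariant under isometries, so
\[
\langle u,w\rangle=\E[u(z)\cdot w(z)],\qquad \|u\|^2=\langle u,u\rangle,\qquad
\cE(u)=\tfrac12\EE|u(Jz)-u(z)|^2
\]
do not depend on $z$.

If $F$ is a scalar covariant field, then so are $F\circ\varphi_t$ and $E_zF(Z_t)$. Integrating over large balls, and using the preservation of volume and the bound on the speed, we get
\begin{equation}\label{stat}
\E F(\varphi_tz)=\EE F(Z_t)=\E F(z).
\end{equation}

We call $u$ \emph{regular} if $u(\varphi_tz)-u(z)=\int_0^tAu(\varphi_{t'}z)\,dt'$ for some covariant field $Au$. In that case \eqref{stat} gives $\langle u,Au\rangle=0$ and $-\langle u,\cL u\rangle=\cE(u)/n_0$. Moreover, in every medium
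\begin{equation}\label{mart}
M^u_t=u(Z_t)-u(Z_0)-\int_0^t\cL u(Z_{t'})\,dt'
\end{equation}
is a martingale, and $\EE|M^u_t|^2=2t\cE(u)/n_0$. If $w$ is covariant and $\lambda>0$, then $u=\int_0^\infty e^{-\lambda t}E_zw(Z_t)\,dt$ is regular and solves $\lambda u-\cL u=w$. This follows by conditioning on the first jump.

To a covariant field $u$ we attach the isometry-invariant pseudometric $\sd$ and the seminorm $[u]$:
\[
\sd(z,z')=\big(\E|u(z)-u(z')|^2\big)^{1/2},\qquad
[u]=\sup\{\sd(z,z'):\ |x-x'|\le1,\ |\theta-\theta'|\le a\}.
\]
When $\dist(z,z')\le\kappa/4$, the laws of $Jz$ and $Jz'$ have a common part of mass at least $c$. By the triangle inequality,
\begin{equation}\label{small}
\sd(z,z')^2\lesssim\cE(u)\qquad\text{if }\dist(z,z')\lesssim\kappa .
\end{equation}

\subsection{Short pieces of trajectories}\label{short}

The \emph{truncated field} is obtained by deleting the noise in every unit lattice cube for which the norm in \eqref{tail} exceeds $N$. Its $C^6$ norm is $O(N)$, and w.o.p.\ it coincides with $H$ on a given ball of radius $T_*^2$. In this subsection and in the appendices the dynamics is driven by the truncated field, unless we say otherwise. Statements that hold w.o.p.\ carry over to $H$.

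For $\theta=(\theta_1,\theta_\perp)$ near $e_1$ put $q=\theta_\perp/(a\theta_1)$ and $\sigma=as$. The section $\Sigma_\sigma=\{s=\sigma/a\}$ has coordinates $(y,q)$. Equations \eqref{flow} become $dy/ds=aq$ and
\[
a\frac{dq}{ds}=\frac{1+a^2|q|^2}k\,(\nabla_y-aq\,\partial_s)\log\rho .
\]
Since $k^{-1}\log\rho=-\sqrt\delta H+O(\delta H^2)$ and $\delta=a^3(1+O(a))$, for $|q|\le a^{-1/50}$ we have
\begin{equation}\label{parax}
\frac{dy}{ds}=aq,\qquad \frac{dq}{ds}=-a^{1/2}\nabla_yH+O(a^{1.4}),\qquad
\frac{d\sigma}{dt}=1+O(a^{1.4}).
\end{equation}
The remainders are bounded in $C^1$ as functions of $(y,q)$. The maps between sections preserve the flux $\rho\,\theta_1\,dy\,d\theta$. Their Jacobians in the coordinates $(y,q)$ therefore lie in $[1/2,2]$.

Let $H_i$ be the part of the field produced by the noise in $\{i+1\le s<i+2\}$. It is supported in $\{i+\frac12\le s\le i+\frac52\}$. Let $(y_i,q_i)$ be the coordinates of the particle when it first reaches $\{s\ge i\}$. Let $\cF_i$ be generated by the noise in $\{s<i+1\}$ and by the jumps, if any, made up to that moment. Put
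\[
p_i=q_i-a^{1/2}\sum_{j<i}\int_i^\infty\nabla_yH_j(s,y_i)\,ds,\qquad
h_i(y)=\int_\R(H_i-\E H_i)(s,y)\,ds .
\]
The pair $(y_i,p_i)$ is $\cF_i$-measurable. The sum has at most two non-zero terms, so $p_i-q_i=O(a^{0.4})$. The mean $\E H_i$ is negligible. Across a unit strip $y$ changes by $O(a^{0.98})$, so we may freeze it in \eqref{parax}. This gives
\begin{equation}\label{rec}
y_{i+1}=y_i+ap_i+O(a^{1.4}),\qquad
p_{i+1}=p_i-a^{1/2}\nabla h_i(y_i)+O(a^{1.4}).
\end{equation}
For the flow these remainders, and $p_i-q_i$, are bounded in $C^1$ as functions of $(y_i,p_i)$. For the noisy process the remainders also absorb the jumps.

The field $h_i$ is centred, independent of $\cF_i$, and $O(N)$ in $C^6$. Its derivatives at a point have moments bounded uniformly in $\delta$. Its covariance is $\Gamma(y-y')$, up to an error that is negligible together with its derivatives. Without truncation the $h_i$ would be stationary and identically distributed.

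Trajectories will start on $\Sigma_0$ at $\cF_0$-measurable points with $|q|\lesssim a^{-1/100}$, and will be followed for $\sigma\lesssim a^{-1/100}$. We write $y(\sigma),q(\sigma)$ for their coordinates on $\Sigma_\sigma$. The estimates for such trajectories hold conditionally on $\cF_0$, and by symmetry they also hold backwards. We stop a trajectory if $|q|$ reaches $a^{-1/50}$ or if it makes $1/a$ jumps. The second event has negligible probability, and by the next lemma so does the first. We shall not mention this stopping again.

\begin{lemma}\label{one}
For the flow and for the noisy process, $\EE|q(t)-q(0)|^2=\beta t+O(1)$. If $t\ge1$, then w.o.p.
\[
|q(\sigma)-q(0)|\le N^2t^{1/2},\qquad |y(\sigma)-y(0)-\sigma q(0)|\le N^2t^{3/2},\qquad 0\le\sigma\le t .
\]
\end{lemma}

\begin{proof}
By \eqref{rec}, $q-q(0)$ is within $O(a^{0.4}(1+t))$ of a martingale. Its increments are $O(a^{1/2}N)$ and have conditional second moments $a\beta+\ngl$. This gives the first claim, and Azuma's inequality gives the second.
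\end{proof}

The next four lemmas are proved in the appendices. The first concerns the untruncated field.

\begin{lemma}\label{hyp}
There are integers $L,C_0$ such that a given $z\in\X$ is w.o.p.\ \emph{hyperbolic}, in the following sense.

(a) $\|D\varphi_t(z)^{\pm1}\|\le\exp(C_0N^{10})$ for $|t|\le LN^8$.

(b) For every covector $\xi$ at $z$ with $\xi(A)=0$ there is $t\in\{-LN^8,LN^5\}$ such that $|(D\varphi_t(z)^*)^{-1}\xi|\ge4|\xi|$.
\end{lemma}

\begin{lemma}\label{sep}
Let two trajectories of the flow start at distance at least $\kappa^2$ in the coordinates $(y,q)$. The increment of $q-q'$ over $0\le\sigma\le n_0$ has second moment at least $cn_0$. With probability at least $c$ its length is at least $cN^6$.
\end{lemma}

\begin{lemma}\label{two}
Let two noisy processes start at $o$ in the same medium, with independent jumps. If $t\ge N^{36}$ and $0\le\sigma,\sigma'\le t$, then $|\EE[q(\sigma)\cdot q'(\sigma')]|\lesssim t^{3/4}$.
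\end{lemma}

\begin{lemma}\label{dens}
There are $c,r_0\in(0,1)$ with the following property. Fix the noise outside the slab $\{1\le s<2/a-1\}$ and a point $(y,q)\in\Sigma_0$. Up to a measure of negligible mass, the law of the image of this point on $\Sigma_2$ under the flow dominates $c$ times the Lebesgue measure on the ball of radius $r_0$ about $(y+2q,q)$.
\end{lemma}

\subsection{The Poincar\'e inequality and additive functionals}

The following is our main technical estimate.

\begin{proposition}\label{poinc}
There is an exponent $C_1$ such that every regular field satisfies
\[
[u]^2\lesssim N^{C_1}\big(\cE(u)+\|Au\|^2\big)+\ngl\|u\|_\infty^2 .
\]
\end{proposition}

We postpone the proof and first derive from it a bound on additive functionals. We need a lemma, independent of the proposition, which passes from the unit scale to the cylinders
\[
\cC_t=\{(s,y):\ |s|\le t/a,\ |y|\le N^2t^{3/2}\}.
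\]

\begin{lemma}\label{cyl}
Let $u$ be covariant, let $t=N^{2j}$ for a fixed integer $j\ge0$, and put $\nu(t)^2=\sup_{t'\le t}\EE|u(Z_{t'})-u(Z_0)|^2$. Then
\[
\sup_{x\in\cC_t}\sd\big(o,(x,e_1)\big)\lesssim\nu(t)+N^4t^{1/2}[u]+\ngl\|u\|_\infty .
\]
The same holds when $\nu$ is defined with the flow in place of $Z$.
\end{lemma}

\begin{proof}
Let $m_\perp(Y)$ and $m_\parallel(t)$ be the suprema of $\sd(o,(x,e_1))$ over $x=(0,y)$ with $|y|\le Y$ and over $x=(s,0)$ with $|s|\le t/a$. Both are subadditive. Put $Q=N^2t^{1/2}$, fix $0\le t'\le t$, and consider the boxes
\[
D_0=\{|s|\le1,\ |y|\le Qt,\ |q|\le Q\},\qquad
D_1=\{|s-t'/a|\le2,\ |y|\le5Qt,\ |q|\le5Q\},
\]
with centres $o$ and $o'$. Their volumes are comparable, and their $\sd$-diameters are $O(m_\perp(Qt)+Q[u])$. Start $Z$ from the uniform law on $D_0$ and write
\[
u(o)-u(o')=[u(o)-u(Z_0)]+[u(Z_0)-u(Z_{t'})]+[u(Z_{t'})-u(o')].
\]
By Lemma~\ref{one} and \eqref{parax}, $Z_{t'}\in D_1$ w.o.p. Given the medium, its density is at most $1/|D_0|$. So the second moment of the last term is $O(\avg_{D_1}\sd(\cdot,o')^2)+\ngl\|u\|_\infty^2$. Hence
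\begin{equation}\label{par}
m_\parallel(t)\lesssim\nu(t)+m_\perp(N^2t^{3/2})+N^2t^{1/2}[u]+\ngl\|u\|_\infty .
\end{equation}

A transversal shift of length $Q't$ is the result of four moves: turn by the angle $\arcsin(aQ')$, advance by $t/a$, turn back, and retreat to $s=0$. Using this for all $Q'\le N^5t^{1/2}$ we obtain
\begin{equation}\label{perp}
m_\perp\big(N^2(N^2t)^{3/2}\big)\lesssim m_\parallel(t)+N^4(N^2t)^{1/2}[u].
\end{equation}
Since $m_\perp(N^2)\le N^2[u]$, the lemma follows from \eqref{par} and \eqref{perp} by induction on $j$.
\end{proof}

Let $n$ be a fixed even power of $N$. We call a covariant field $w$ \emph{$n$-local} if $w(o)$ is at negligible $L^2$ distance from a function of the noise in $\frac12\cC_{N^2n}$.

\begin{proposition}\label{add}
There is an exponent $C_2$, independent of $n$, with the following property. If $w$ is $n$-local, $\|w\|_\infty\lesssim1$ and $\E w(o)=0$, then for $1\le t\le T_*$
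\[
\EE\sup_{t'\le t}\Big|\int_0^{t'}w(Z)\Big|^2\lesssim N^{C_2}\,n\,t\,\|w\|^2+\ngl .
\]
\end{proposition}

\begin{proof}
No exponent $C$ in this proof depends on $n$. Put $n'=N^2n$ and suppose first that $t\ge n'$. Let $u$ solve $t^{-1}u-\cL u=w$. Then $\|u\|_\infty\lesssim T_*$ and
\[
\Theta:=t^{-1}\|u\|^2+\cE(u)/n_0=\langle w,u\rangle .
\]
The equation gives $\|Au\|^2\lesssim\Theta+\|w\|^2$, and \eqref{mart} gives $\nu(n')^2\lesssim n'\Theta+n'^2\|w\|^2$. By Proposition~\ref{poinc} and Lemma~\ref{cyl},
\begin{equation}\label{dstar}
\sd_*:=\sup_{x\in\cC_{n'}}\sd(o,(x,e_1))\lesssim N^C\big(\sqrt{n\Theta}+n\|w\|\big)+\ngl .
\end{equation}

Regard $u(\cdot,e_1)$ and $w(\cdot,e_1)$ as stationary fields, and let $\Pi_j$ be the average over the shifts in $2^j\cC_{n'}$. The $\Pi_j$ are commuting self-adjoint contractions of $L^2(\mathbb P)$. The covariance of $w(x,e_1)$ and $w(x',e_1)$ is negligible unless $x-x'\in\cC_{n'}$. Therefore
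\[
\|\Pi_jw\|\le2^{-jd/2}\|w\|+\ngl,\qquad
\|(I-\Pi_j)u\|\le\min(2^j\sd_*,2\|u\|_\infty).
\]
Insert the identity $I=\Pi_0\cdots\Pi_N+\sum_{j=0}^N\Pi_0\cdots\Pi_{j-1}(I-\Pi_j)$ into $\langle w,u\rangle$. Since $d\ge2$, we get $\Theta\lesssim N\|w\|\sd_*+\ngl$. Together with \eqref{dstar} this gives $\Theta\lesssim N^Cn\|w\|^2+\ngl$.

By \eqref{mart}, $\int_0^tw(Z)=M^u_t+u(Z_0)-u(Z_t)+t^{-1}\int_0^tu(Z)$, so
\[
\EE\Big|\int_0^tw(Z)\Big|^2\lesssim t\Theta\lesssim t\,(N^Cn\|w\|^2+\ngl).
\]
For $t\le n'$ the same bound holds, because the left side is at most $t^2\|w\|^2$. By \eqref{stat} it holds for every time interval of length $t$. The dyadic decomposition of Rademacher and Menshov bounds the maximum over integer times at the cost of a factor $O(\log^2T_*)=O(N)$. The remaining times contribute at most $\sum_{i\le t}\EE(\int_i^{i+1}|w(Z)|)^2\le2t\|w\|^2$.
\end{proof}

\section{The proof of Proposition \ref{poinc}}

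Fix a regular field $u$. In this section $\cR$ stands for any quantity that is
\[
O\big(N^C(\cE(u)+\|Au\|^2)\big)+\ngl\|u\|_\infty^2 .
\]
We must show that $[u]^2\le\cR$. By \eqref{stat}, if $t$ is at most a power of $N$, then
\begin{equation}\label{along}
\E\sup_{|t'|\le t}|u(\varphi_{t'}z)-u(z)|^2\le4t^2\|Au\|^2\le\cR .
\end{equation}

The idea is as follows. Take two points at distance $\kappa$ and flow them backwards until they are far apart. By \eqref{small} and \eqref{along}, $u$ has nearly the same value at the two endpoints. If the medium that moves the points were independent of $u$, this would force $u$ to be locally almost constant. We show that, on average over many slabs, the medium may indeed be replaced by an independent copy.

\subsection{Two auxiliary lemmas}

\begin{lemma}\label{avg}
Let $B$ be a ball of radius $r_0$ in a section, whose centre satisfies $|q|\lesssim a^{-1/100}$. Then $[u]^2\lesssim\int_B\int_B\sd^2+\cR$.
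\end{lemma}

\begin{proof}
We may take the section to be $\Sigma_0$. Let $\mathcal B=\{|s|\le1,\ (y,q)\in\frac12B\}$, with centre $z_*$; dilations are taken about the centre. W.o.p.\ the flow carries $\mathcal B$ into $B$ in a time of length at most $2a$, and the image of the measure $ds\,dy\,dq$ is at most $C\,dy\,dq$. So \eqref{along} gives $\avg_{\mathcal B\times\mathcal B}\sd^2\lesssim\int_B\int_B\sd^2+\cR$.

Let $z$ satisfy $|x-x_*|\le r_0/100$ and $|\theta-\theta_*|\le ar_0/100$. Choose an isometry $g$ according to the Haar measure conditioned on $gz_*\in\frac12\mathcal B$. Then $gz_*$ and $gz$ lie in $\mathcal B$, and their laws are at most a constant times the uniform law on $\mathcal B$. Comparing both with an independent uniform point of $\mathcal B$, we find
\[
\sd(z_*,z)^2=\avg_g\sd(gz_*,gz)^2\lesssim\avg_{\mathcal B\times\mathcal B}\sd^2 .
\]
Any pair in the definition of $[u]$ is joined by a bounded number of pairs isometric to such a pair $(z_*,z)$.
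\end{proof}

\begin{lemma}\label{tropp}
Let $(G_i)$ be a finite adapted sequence of symmetric matrices of order $\mathsf n$ with $0\le G_i\le I$. Let $\bar G_i$ be the conditional expectation of $G_i$ given the past. With probability at least $1-e^{-N}$,
\[
\sum_i\bar G_i\le2\sum_iG_i+2(N+\log\mathsf n)I .
\]
\end{lemma}

\begin{proof}
The conditional expectation of $e^{-G_i}$ is at most $I-\bar G_i/2\le e^{-\bar G_i/2}$. By \cite[Lemma 2.1]{Tr}, a consequence of Lieb's concavity theorem, this implies that $\operatorname{tr}\exp\sum_{i\le j}(\bar G_i/2-G_i)$ is a supermartingale. Its initial value is $\mathsf n$, and Markov's inequality gives the claim.
\end{proof}

\subsection{The quadratic forms}

Set $\ell=2n_0$, $t_1=N^{96}$, $t_2=N^{144}$ and $Q=N^2t_2^{1/2}$. Let $D\subset\Sigma_0$ be the box
\[
|y|_\infty\le10Qt_2,\qquad |q|_\infty\le10Q .
\]
For $b\in20Q\ell\,\mathbb Z^k$ with $|b|_\infty\le Qt_2$, put $B_b=\{|y-b|_\infty\le Q\ell,\ |q|\le Q\}$. Then $|B_b|\lesssim N^{160k}$ and $\sum_b|B_b|\gtrsim|D|$.

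For $0\le j\le t_2/\ell-1$ define a random quadratic form on $L^2(D)$ by
\begin{equation}\label{G}
G_{j,b}(f)=\sum_{i\in\{n_0+2,\,n_0+6\}}\ \int_{B_b}\avg_{|v'-v|\le\kappa}
\chi\,|f(\psi v)-f(\psi v')|^2\,dv .
\end{equation}
Here $v,v'$ are points of $\Sigma_{j\ell+i}$, and $\psi$ carries them back to $\Sigma_0$ along the flow in the truncated field. The factor $\chi$ is the indicator that both trajectories keep $|q|\le4Q$ on the way. When $\chi=1$ they end in $D$. By \eqref{small} and \eqref{along},
\begin{equation}\label{Gup}
\E G_{j,b}(u)\le\cR .
\end{equation}

We dominate all these forms by a deterministic one. Divide $D$ into cells of side $t_1^{3/2}$ in $y$ and $t_1^{1/2}$ in $q$; each has volume $N^{192k}$. Let $\Pi f$ be the average of $f$ over cells, and $\bar f$ its average over $D$. The map $\psi$ is injective with Jacobian in $[1/2,2]$. Hence $G_{j,b}(f)\lesssim\int_S|f-\bar f|^2$ for a set $S\subset D$ of volume $O(N^{160k})$. We also have $\sup|\Pi f-\bar f|^2\le N^{-192k}\int_D|f-\bar f|^2$. So, in every medium,
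\begin{equation}\label{N}
G_{j,b}(f)\le\cN(f):=C\int_D|f-\Pi f|^2+CN^{-32}\int_D|f-\bar f|^2 .
\end{equation}

To estimate $\sd$ between two points of $D$, first change the direction and then translate. The translation is controlled by Lemma~\ref{cyl} for the flow, with the axis of the cylinder turned to that direction, and by \eqref{along}. We obtain $\sd^2\lesssim N^8t_1[u]^2+\cR$ within a cell, and $\sd^2\lesssim N^8t_2[u]^2+\cR$ within $D$. Therefore
\begin{equation}\label{Nup}
\E\cN(u)\lesssim N^{120}|D|\,[u]^2+\cR .
\end{equation}

\subsection{The replacement of the medium}

Let $\mathcal G_j$ be generated by the noise in $\{s<j\ell/a+1\}$. The form $G_{j,b}$ is $\mathcal G_{j+1}$-measurable. Given $\mathcal G_j$, it depends only on the noise with $|y-b|_\infty<6Q\ell$. So for fixed $j$ these forms are conditionally independent given $\mathcal G_j$. For deterministic $f$ put
\[
\bar G_{j,b}(f)=\E[G_{j,b}(f)\mid\mathcal G_j].
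\]
By $\bar G_{j,b}(u)$ we mean the value of this random form at the restriction of $u$ to $D$.

Divide $D$ into cubes of side comparable to $\kappa$. Consider the functions that are constant on each cube, modulo constants, with the Euclidean norm $\cN^{1/2}$. The logarithm of the dimension of this space is $O(N^{11})$. Order the pairs $(j,b)$ lexicographically, and let the past of $(j,b)$ consist of $\mathcal G_j$ and the earlier forms. By \eqref{N} and Lemma~\ref{tropp}, w.o.p.
\[
\sum_{j,b}\bar G_{j,b}(f)\le2\sum_{j,b}G_{j,b}(f)+CN^{11}\cN(f)
\]
for all such $f$ simultaneously.

We may thus take for $f$ the average of $u$ over the small cubes, component by component. By \eqref{small}, $\E\int_D|u-f|^2\le\cR$. All our forms are bounded by $C\int_D|\cdot|^2$, and their number is at most a power of $N$. With \eqref{Gup} and \eqref{Nup} we conclude that
\begin{equation}\label{upper}
\sum_{j,b}\E\bar G_{j,b}(u)\lesssim N^{131}|D|\,[u]^2+\cR .
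\end{equation}

\subsection{The lower bound}

We claim that
\begin{equation}\label{lower}
|B_b|\,[u]^2\lesssim\E\bar G_{j,b}(u)+\cR .
\end{equation}
There are about $N^{132}/2$ values of $j$. So \eqref{upper} and \eqref{lower} give
\[
N^{132}|D|\,[u]^2\lesssim N^{131}|D|\,[u]^2+\cR,
\]
which proves the proposition, since $[u]$ is finite.

To prove \eqref{lower}, let $\eta'$ be an independent copy of $\eta$. Form the hybrid noise equal to $\eta$ on $\{s<j\ell/a+1\}$ and to $\eta'$ elsewhere. Then $\bar G_{j,b}(u)$ is the average over $\eta'$ of \eqref{G}, in which $\psi$ is computed in the hybrid medium and $u$ in the original one. Let $\zeta,\zeta'$ be the points where the trajectories from $v,v'$ reach $\Sigma_{j\ell}$. W.o.p.\ they keep $|q|\le2Q$ until then, and we restrict attention to this event.

Between $\Sigma_{j\ell}$ and $\Sigma_0$ the two media agree. For a point of $\Sigma_{j\ell}$ with $|q|\le2Q$, let $\operatorname{err}$ be the size of the change of $u$ along its backward trajectory to $\Sigma_0$. If that trajectory leaves $\{|q|\le4Q\}$, set $\operatorname{err}=2\|u\|_\infty$ instead. Then
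\[
|u(\zeta)-u(\zeta')|^2\lesssim\chi|u(\psi v)-u(\psi v')|^2+\operatorname{err}(\zeta)^2+\operatorname{err}(\zeta')^2 .
\]
At each fixed point $\E\operatorname{err}^2\le\cR$, by \eqref{along} and Lemma~\ref{one}. The map $v\mapsto\zeta$ is injective, has Jacobian in $[1/2,2]$, and takes values in a deterministic set of volume $O(|B_b|)$. So the last two terms contribute $\cR$ after integration over $v,v'$. It remains to show that, for fixed $v,v'$ with $\kappa/2\le|v-v'|\le\kappa$, one of the two values of $i$ gives
\begin{equation}\label{pair}
[u]^2\lesssim\E|u(\zeta)-u(\zeta')|^2+\cR,
\end{equation}
where the average is over $\eta$ and $\eta'$.

Let $(Y,P)$ be the difference of the coordinates $(y,q)$ of the two trajectories after $n_0$ units of backward motion. Its law is the same for both values of $i$. By Lemma~\ref{sep}, $|P|\gtrsim N^6$ with probability at least $c$. The inequality $|Y-\sigma P|\ge|P|$ holds throughout at least one of the intervals $0\le\sigma\le2$ and $4\le\sigma\le6$. Let $\mathcal A$ be the event that the straight continuations of the two trajectories from $\Sigma_{j\ell+2}$ to $\Sigma_{j\ell}$ keep their $y$-coordinates at least $N^5$ apart. By Lemma~\ref{one}, $\mathcal A$ has probability at least $c/3$ for one of the two values of $i$. Fix this value.

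Condition on $\eta$ and on the part of $\eta'$ in $\{s\ge(j\ell+2)/a-1\}$. This fixes $u$, the two points on $\Sigma_{j\ell+2}$, and the event $\mathcal A$. By Lemma~\ref{one} each trajectory stays w.o.p.\ within $O(N^2)$ of its straight continuation. On $\mathcal A$, therefore, $\zeta$ and $\zeta'$ agree w.o.p.\ with functions of the noise in disjoint families of cubes, and these functions are conditionally independent. By Lemma~\ref{dens}, the law of $\zeta$ dominates $c$ times the Lebesgue measure on a ball $B$ of radius $r_0$, up to negligible mass. On $\mathcal A$ the conditional mean of $|u(\zeta)-u(\zeta')|^2$ is thus at least
\[
c\inf_{\lambda}\int_B|u-\lambda|^2-\ngl\|u\|_\infty^2
=\frac c{2|B|}\int_B\int_B|u(v_1)-u(v_2)|^2\,dv_1dv_2-\ngl\|u\|_\infty^2 .
\]
The event $\mathcal A$ and the ball $B$ depend only on $\eta'$, whereas $u$ depends only on $\eta$. Averaging over $\eta$ turns the double integral into $\int_B\int_B\sd^2$. Lemma~\ref{avg} now gives \eqref{pair}. \qed

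\section{The proof of Theorem \ref{main}}

\subsection{The limit of the noisy process}

Fix an even power $n\ge N^{36}$ of $N$ so large that
\begin{equation}\label{n}
N^{C_2+1}n^{-1/4}\le N^{-2}.
\end{equation}
Let $\tau$ be an independent exponential time of mean $n$. Put
\[
f_1(z)=\theta,\qquad f_2(z)=\theta\otimes\theta-I/d,\qquad g_l(z)=E_zf_l(Z_\tau),\quad l=1,2 .
\]
The fields $g_l$ are regular, and $\cL g_l=(g_l-f_l)/n$. The mean $\E g_l(o)$ is invariant under the isometries that fix $o$, so it is a multiple of $f_l(o)$. We can therefore write
\[
g_l=(1-\gamma_l)f_l+w_l,\qquad \E w_l=0 .
\]

\begin{lemma}\label{corr}
The fields $w_l$ are $n$-local, and
\[
\gamma_1=\tfrac12\beta a^2n\,(1+O(1/N)),\qquad a^2n\lesssim\gamma_2\lesssim a^2n,\qquad
\|w_l\|^2\lesssim a^2Nn^{3/4}.
\]
\end{lemma}

\begin{proof}
Start at $o$. W.o.p.\ $\tau\le Nn$ and, by Lemma~\ref{one}, the particle stays in $\frac14\cC_{N^2n}$ until time $\tau$. Stopping it when it leaves this set proves locality.

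By \eqref{parax}, the coordinate $q$ at time $\tau$ is w.o.p.\ within $O(a^{0.4})$ of its value on $\Sigma_\tau$. Its second moment is thus $\beta n+O(1)$. The formulas for $\gamma_l$ follow from $\gamma_1=\EE(1-\theta_\tau\cdot e_1)$ and $\gamma_2=(d/k)\EE(1-(\theta_\tau\cdot e_1)^2)$.

Let $(Z',\tau')$ be an independent copy of $(Z,\tau)$ in the same medium. Then
\[
\|w_l\|^2\le\E|g_l(o)-f_l(o)|^2=\EE\big[(f_l(Z_\tau)-f_l(o))\cdot(f_l(Z'_{\tau'})-f_l(o))\big].
\]
The product on the right equals a constant times $a^2q\cdot q'$, up to $O(a^3(|q|+|q'|)^3)$. Lemma~\ref{two} with $t=Nn$ gives the last bound.
\end{proof}

\begin{proposition}\label{noisy}
Let $M=M^{g_1}$, let $T\ge1$, and suppose that $t=T/a^2\le T_*$. Start $Z$ from any law that does not depend on the medium. Then $\EE|M_t|^2=\beta T(1+O(1/N))$. There are numbers $c_\delta=(2/\beta)(1+O(1/N))$ and $b_\delta=(\beta/d)(1+O(1/N))$ such that
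\begin{align}
\EE\sup_{t'\le t}|\delta(x_{t'}-x_0)-c_\delta M_{t'}|^2&\lesssim1+T/N^2,\label{approx}\\
\EE\sup_{t'\le t}|\langle M\rangle_{t'}-b_\delta a^2t'I|^2&\lesssim T .\label{bracket}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{mart},
\begin{equation}\label{dec}
\frac{\gamma_l}n\int_0^tf_l(Z)=M^{g_l}_t+g_l(Z_0)-g_l(Z_t)+\frac1n\int_0^tw_l(Z).
\end{equation}
By Proposition~\ref{add}, Lemma~\ref{corr} and \eqref{n}, the running maximum of the last term has second moment $O(T/N^2)$. Since $\langle f_l,w_l\rangle=0$,
\[
\EE|M^{g_l}_t|^2=-2t\langle g_l,\cL g_l\rangle=\frac{2t}n\big(\gamma_l(1-\gamma_l)\|f_l\|^2-\|w_l\|^2\big).
\]
This equals $\beta T(1+O(1/N))$ for $l=1$, and is $O(T)$ for $l=2$.

Up to the negligible sum of the jumps, $\delta(x_t-x_0)=(\delta/a)\int_0^t\rho\,\theta$. The field $(\rho-\E\rho)\theta$ satisfies the assumptions of Proposition~\ref{add} and has norm $O(\sqrt\delta)$. So we may replace $\rho$ by $\E\rho=1+O(\sqrt\delta)$. Now \eqref{dec} with $l=1$ gives \eqref{approx}, with $c_\delta=\delta n\,\E\rho/(a\gamma_1)$.

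The predictable bracket of $M$ is $\int_0^t\cQ(Z)$, where $\cQ(z)=n_0^{-1}E[(g_1(Jz)-g_1(z))^{\otimes2}]$. By symmetry $\E\cQ=b_\delta a^2I+b'f_2$. Taking the trace and using the value of $\EE|M_t|^2$ gives the asymptotics of $b_\delta$. Positivity gives $|b'|\lesssim a^2$. By \eqref{dec} with $l=2$, the running maximum of $b'\int f_2(Z)$ has second moment $O(T)$.

Finally, $\cQ-\E\cQ$ is $n$-local for the same reason as $w_1$. Lemma~\ref{one} shows that $|g_1(z)-\theta|\lesssim aN^2(Nn)^{1/2}$ w.o.p., so $\|\cQ\|\lesssim a^2N^5n$. By Proposition~\ref{add}, this field contributes $O(N^{C_2+10}n^3a^2T)=O(T)$ to \eqref{bracket}.
\end{proof}

\subsection{The removal of the noise}

\begin{proposition}\label{shadow}
Let $B\subset\X$ be a ball of radius $r\in[1/T_*,1]$. W.o.p.\ the medium has the following property. The flow and the noisy process, both started from the uniform law on $B$, can be coupled so that, outside an event of negligible probability, their $x$-components stay within distance $5$ for $0\le t\le T_*$.
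\end{proposition}

\begin{proof}
Let $K=\lceil T_*/a\rceil$. Let $B'$ be the set of $z\in B$ such that $\bar z_i=\varphi_{ia}z$ is hyperbolic for all $0\le i\le K$. By Lemma~\ref{hyp}, \eqref{stat} and Markov's inequality, w.o.p.\ $|B\setminus B'|\le\ngl|B|$. Also w.o.p.\ $H$ is $O(N)$ in $C^6$ on the concentric ball of radius $T_*^2$. Fix such a medium.

Fix the times and values of the jumps as well. W.o.p.\ each interval $[ia,(i+1)a]$, $i<K$, contains at most $N$ of them. For $\lambda\in[0,1]$ let $f_i^\lambda$ be the evolution over this interval with each jump $(\xi,\Omega)$ replaced by $(\lambda\xi,\lambda\Omega)$. In the region of interest the first two derivatives of $f_i^\lambda$ are bounded, and $\|\partial_\lambda f_i^\lambda\|_{C^1}\lesssim N\kappa$.

\emph{Step 1: the linearized equation.} For $z\in B'$ consider the operator
\[
\mathsf L:(v_i)_{i=0}^K\mapsto\big(v_{i+1}-D\varphi_a(\bar z_i)v_i\big)_{i=0}^{K-1}.
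\]
We claim that it has a right inverse of $\ell^2$ norm at most $\Lambda=\exp(CN^{10})$. By duality it suffices to prove $\|\xi\|\le\Lambda\|\mathsf L^*\xi\|$ for every sequence of covectors $\xi_i$ at $\bar z_i$, $1\le i\le K$.

Extend $\xi$ by zero to all integers. Let $U_{j,i}$ transport covectors from $\bar z_i$ to $\bar z_j$ along the flow. The components of $\mathsf L^*\xi$ are $\epsilon_i=\xi_i-U_{i,i+1}\xi_{i+1}$ for $0\le i\le K$, and $\epsilon_i=0$ for other $i$. Put $\epsilon=\sum|\epsilon_i|$, and choose $i$ so that $|\xi_i|$ is maximal.

The field $aA$ is invariant under the flow and has length comparable to one. Hence $|\xi_i(aA)|=|\sum_{j\ge i}\epsilon_j(aA)|\lesssim\epsilon$, and $\xi_i=\xi^0+O(\epsilon)$ with $\xi^0(A)=0$. By Lemma~\ref{hyp}(b), $|U_{j,i}\xi^0|\ge4|\xi^0|$ for some $j$ with $|j-i|\le LN^8/a$. By Lemma~\ref{hyp}(a), $|\xi_j-U_{j,i}\xi^0|\lesssim\epsilon\exp(C_0N^{10})$. Since $|\xi_j|\le|\xi_i|$, we get $|\xi_i|\lesssim\epsilon\exp(C_0N^{10})$. This proves the claim.

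\emph{Step 2: the shadowing map.} Use normal coordinates around each $\bar z_i$. Let $\mathcal U$ be the set of sequences $\mathbf z=(z_0,\dots,z_K)$ with $\dist(z_i,\bar z_i)<\kappa^{1/2}$ for all $i$. Put
\[
F^\lambda(\mathbf z)=\big(z_{i+1}-f_i^\lambda(z_i)\big)_{i=0}^{K-1}.
\]
On $\mathcal U$ the derivative $DF^\lambda$ is within $O(\kappa^{1/2})$ of $\mathsf L$, so it has a right inverse of norm at most $2\Lambda$. Let $\mathcal Y^\lambda$ be the solution of $DF^\lambda\,\mathcal Y=-\partial_\lambda F^\lambda$ that is shortest in the Riemannian metric of $\X^{K+1}$:
\[
\mathcal Y^\lambda=-(DF^\lambda)^*\big(DF^\lambda(DF^\lambda)^*\big)^{-1}\partial_\lambda F^\lambda .
\]
This vector field, its derivative and its divergence are bounded by $(K\Lambda)^CN\kappa\le\kappa^{3/4}$. The value of $F^\lambda$ is constant along its integral curves. So the curve that starts at $(\bar z_i)$ at $\lambda=0$ stays in $\mathcal U$, and at $\lambda=1$ it arrives at an orbit of the noisy process. Let $\Psi(z)$ be the initial point of that orbit.

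On $\{F^\lambda=0\}$, the field $\mathcal Y^\lambda$ is the shortest solution of $v_{i+1}-Df_i^\lambda v_i=\partial_\lambda f_i^\lambda$. This description involves no coordinates, and the orbit is determined by $z_0$. Thus $v_0$ is a smooth $\lambda$-dependent vector field on $\X$, the same for all $z\in B'$. The map $\Psi$ is the restriction of its flow to $B'$, and is therefore injective.

\emph{Step 3: the Jacobian.} The change of variables $\mathbf z\mapsto(z_0,F^\lambda(\mathbf z))$ is block triangular with determinant one. In the new variables the flow of $\mathcal Y^\lambda$ fixes the second component. Its Jacobian at $(\bar z_i)$ therefore equals the Jacobian of $\Psi$ at $z$, computed in the chart. By the bound on the divergence, $\Psi$ changes volume by a factor $1+O(\kappa^{1/2})$.

It follows that the image under $\Psi$ of $1_{B'}dz/|B|$ is within
\[
O\big(|B\setminus B'|/|B|+\kappa^{1/2}/r\big)=\ngl
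\]
of the uniform law on $B$, in total variation. This holds for each admissible realization of the jumps. Pairing the flow from $z$ with the noisy orbit from $\Psi(z)$, and correcting on an event of negligible probability, we obtain a coupling. The two paths are within $\kappa^{1/2}$ at the times $ia$. Between such times each $x$-component moves by at most $2+N\kappa$.
\end{proof}

\subsection{The end of the proof}

For $T$ and $r$ as in the theorem we have $2T/a^2\le T_*$ and $r\ge1/T_*$.

We first prove (iii). The jumps of $M$ are bounded by $2$. By \eqref{bracket}, the bracket of $T^{-1/2}M_{Tt/a^2}$ converges to $(\beta/d)tI$ in $L^2$, uniformly for $t\in[0,2]$. By \eqref{approx}, the difference between $T^{-1/2}\delta(x_{Tt/a^2}-x_0)$ and $c_\delta T^{-1/2}M_{Tt/a^2}$ tends to zero in the same sense. Any sequence $\delta\to0$ has a subsequence along which both statements hold conditionally on almost every medium. In such a medium the martingale functional central limit theorem \cite[Theorem 7.1.4]{EK} applies. The rescaled noisy path converges to the Brownian motion with covariance
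\[
\frac4{\beta^2}\cdot\frac\beta d\,tI=\frac4{d\beta}\,tI .
\]
Proposition~\ref{shadow} transfers this to the flow, and \eqref{clock} transfers it to \eqref{ham}. This proves (iii).

For (ii), average (iii) over the medium, taking the ball of radius $\delta$ about $z$. By invariance, the averaged law of \eqref{resc} for any starting point in this ball is the image of the law for $z$ under a rotation by an angle at most $\delta$. So the limit for $z$ is the same.

The expectation in (i) does not depend on $z$, so we may take $z$ uniform in the unit ball about $o$. By Proposition~\ref{shadow} and \eqref{clock}, w.o.p.
\[
X^\delta_z(T)-X^\delta_z(0)=\delta(x_t-x_0)+O(\delta)\quad\text{for some }t\text{ with }|a^2t-T|\lesssim aT .
\]
By Doob's inequality, the oscillation of $M$ over this range of $t$ has second moment $O(aT)$. The exceptional event contributes a negligible amount. Indeed, $|M|\lesssim T_*$, and conservation of energy gives $|X^\delta_z(T)|\lesssim(1+H_*)(T/\delta)^2$. Proposition~\ref{noisy} now yields
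\[
\big(\E|X^\delta_z(T)-X^\delta_z(0)|^2\big)^{1/2}=(4T/\beta)^{1/2}+O(1+\sqrt T/N).
\]
Squaring gives (i). \qed

\appendix

\section{The proofs of Lemmas \ref{hyp}--\ref{two}}

\subsection{Expansion over a bounded interval}

We consider two linear recursions for the flow. Both have the form
\begin{equation}\label{lin}
\sM_{i+1}=\left(I+\begin{pmatrix}0&aI\\-a^{1/2}S_i&0\end{pmatrix}+O(a^{1.4})\right)\sM_i,\qquad\sM_0=I .
\end{equation}
In the \emph{tangent case}, $\sM_i$ is the derivative of $(y_0,p_0)\mapsto(y_i,p_i)$, and $S_i=\nabla^2h_i(y_i)$. In the \emph{pair case} we have two trajectories with difference $\Delta_i=(Y_i,P_i)=(y_i-y_i',p_i-p_i')$. By \eqref{rec}, $\Delta_i=\sM_i\Delta_0$, with $S_i=\int_0^1\nabla^2h_i(y_i'+\lambda Y_i)\,d\lambda$.

For a subspace $F$ put $m(\sM,F)=\min\{|\sM v|:v\in F,\ |v|=1\}$. This quantity is supermultiplicative: $m(\sM'\sM,F)\ge m(\sM',\sM F)\,m(\sM,F)$. Put also $\Phi(\Delta)=\min(\log|\Delta|,0)$.

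\begin{lemma}\label{block}
There are an integer $L$ and $r_1\in(0,1)$ such that the following hold conditionally on $\cF_0$.

(a) In both cases $\max_{i\le L/a}\log\|\sM_i^{\pm1}\|$ has a bounded second moment, and it is at most $N^2$ w.o.p.

(b) In the tangent case $\E\log m(\sM_{L/a},F)\ge1$ for every $k$-plane $F$ within distance $r_1$ of a Lagrangian plane.

(c) In the pair case $\E\Phi(\Delta_{L/a})\ge\Phi(\Delta_0)+1$ whenever $0<|\Delta_0|\le r_1$.
\end{lemma}

\begin{proof}
Fix any $L$ and a unit vector $v$. By Taylor's formula, the increment of $\log|\sM_iv|$ is $O(a^{1/2}N)$, and its conditional mean and variance are $O(a)$. The inverse transpose of $\sM_i$ obeys a recursion of the same type. Applying Doob's and Azuma's inequalities to a basis of vectors gives (a).

Let $S(\sigma)$ be the Brownian motion in symmetric $k\times k$ matrices whose covariance per unit time is that of the untruncated $\nabla^2h_0(0)$. It is non-degenerate, because $\int(\xi\cdot G\xi)^2\hat\Gamma(\xi)\,d\xi>0$ for every symmetric $G\ne0$. Consider
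\[
d\bar\sM=\begin{pmatrix}0&I\,d\sigma\\-dS&0\end{pmatrix}\bar\sM,\qquad\bar\sM(0)=I .
\]
Products of the noise matrices vanish, so the It\^o and Stratonovich forms agree and $\bar\sM$ is symplectic. The noise directions are all the lower left symmetric blocks. Bracketing them twice with the drift gives all the upper right symmetric blocks, and these two families generate the symplectic Lie algebra. By H\"ormander's theorem $\bar\sM(1)$ has a density on $\mathrm{Sp}(2k,\R)$.

We use the following theorem; see \cite{GM}, \cite[Proposition A.IV.3.4]{BL}, and the summary in \cite[Section 2]{BS}. Suppose that a law on $\mathrm{Sp}(2k,\R)$ has a finite logarithmic moment and that its support generates a Zariski dense subgroup. Then the Lyapunov exponents of the i.i.d.\ product satisfy $\lambda_1>\dots>\lambda_k>0$. Moreover, the volume in each given Lagrangian plane grows almost surely at the rate $\lambda_1+\dots+\lambda_k$.

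The quantity $m(\sM,F)$ is at least the expansion of volume in $F$ divided by $\|\bigwedge^{k-1}\sM\|$. By uniform integrability, $\liminf_j j^{-1}\E\log m(\bar\sM(j),F)\ge\lambda_k$ for each Lagrangian $F$. By continuity and compactness we can choose integers $j(F)\le j_0$ with $\E\log m(\bar\sM(j(F)),F)\ge1$. Concatenating such intervals gives $\E\log m(\bar\sM(L),F)\ge L/j_0-C$, uniformly in $F$. Fix $L$ so that the right side is at least $2$.

Suppose that (b) or (c) fails along a sequence with $\delta\to0$ and $r_1\to0$. In the pair case, (a) shows that $\max_i|\Delta_i|\to0$ in probability. In both cases, then, the conditional covariances of $S_i$ converge to that of $S(1)$, while the increments in \eqref{lin} tend to zero. By the diffusion approximation theorem \cite[Theorem 7.4.1]{EK}, $\sM_{L/a}$ converges in law to $\bar\sM(L)$. Along a subsequence $F$ converges to a Lagrangian plane, or $\Delta_0/|\Delta_0|$ converges to a unit vector, which lies in some Lagrangian plane. Part (a) gives uniform integrability. So the lower limit of the expected gain in (b) or (c) is at least $2$, a contradiction.
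\end{proof}

\subsection{The proof of Lemma \ref{hyp}}

The closed form $\omega=d(\rho^{1/k}\theta\cdot dx)$ has kernel $\R A$, so the flow preserves it. It identifies the covectors that annihilate $A$ with vectors modulo $A$, and hence with vectors tangent to a section. On a section, $\omega/a=dp\wedge dy+O(a^{0.4})$.

Put $t_-=LN^8$ and $t_+=LN^5$. By \eqref{stat} it suffices to show that $\varphi_{t_-}o$ is hyperbolic w.o.p., and for this we may use the truncated field. By \eqref{parax}, $\varphi_to$ is within time $a$ of $\Sigma_t$ for $t\le2t_-$. Passing between the norms on $\X$ and those of the coordinates $(y,p)$ therefore costs only powers of $a$. Lemma~\ref{block}(a), applied to $2N^8$ consecutive intervals of length $L$, gives (a).

Let $F=\{dy=0\}$ at $o$, and let $F'$ be its image on $\Sigma_{t_-}$. All images of $F$ are Lagrangian for $\omega$, so Lemma~\ref{block}(b) applies to them. Let $\sM_-$ be the derivative of the map from $\Sigma_0$ to $\Sigma_{t_-}$, and $\sM_+$ that of the map from $\Sigma_{t_-}$ to $\Sigma_{t_-+t_+}$. Truncate the values of $\log m$ over each interval of length $L$ at $\pm N^2$. This changes their conditional means negligibly. By supermultiplicativity and Azuma's inequality, w.o.p.
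\[
m(\sM_-,F)\ge e^{N^8/2},\qquad m(\sM_+,F')\ge e^{N^5/2},\qquad\|\sM_+\|\le e^{N^7}.
\]

Let $v$ be a unit vector tangent to $\Sigma_{t_-}$. If $\dist(v,F')\le e^{-2N^7}$, then $|\sM_+v|\ge\frac12e^{N^5/2}$. Otherwise there is a unit vector $f\in F'$ with $|\omega(v,f)|/a\gtrsim e^{-2N^7}$. Since $|\sM_-^{-1}f|\le e^{-N^8/2}$ and $\omega$ is invariant, $|\sM_-^{-1}v|\gtrsim e^{N^8/2-2N^7}$. In either case the expansion exceeds any fixed power of $1/a$. This proves (b). \qed

\subsection{The proof of Lemma \ref{sep}}

Split $[0,n_0]$ into $\lfloor n_0/L\rfloor$ intervals of length $L$ and a remainder. Call an interval \emph{wide} if $|\Delta|>r_1$ at its start. By Lemma~\ref{block}, the conditional mean increment of $\Phi(\Delta)$ is at least $-C$ on a wide interval and at least $1$ on any other. Now $\Phi\le0$, while $\Phi(\Delta_0)\ge-3N^{11}$ and $n_0=N^{12}$. So the expected number of wide intervals is at least $cn_0$.

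By \eqref{rec}, $P$ is within $o(1)$ of a martingale. Its quadratic variation grows, per unit of $\sigma$, at the rate
\[
\E|\nabla h_i(y)-\nabla h_i(y')|^2\gtrsim\min(|y-y'|^2,1).
\]
Consider the first $\sigma_0$ units of a wide interval that starts from $(Y,P)$. With probability at least $1/2$, the difference $y-y'$ stays there within $C\sigma_0^{3/2}$ of $Y+\sigma P$. The latter has length at least $c\sigma_0r_1$ for a fixed fraction of $\sigma\in[0,\sigma_0]$. Taking $\sigma_0$ to be a small constant, we see that each wide interval adds at least a constant to the expected quadratic variation.

The second moment of the increment of $P$ is therefore at least $cn_0$. Its fourth moment is $O(n_0^2)$ by Burkholder's inequality. The Paley--Zygmund inequality completes the proof, since $P-(q-q')=o(1)$. \qed

\subsection{The proof of Lemma \ref{two}}

Since $\Gamma$ vanishes outside the unit ball, \eqref{rec} gives
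\begin{equation}\label{occ}
|\EE[q(\sigma)\cdot q'(\sigma')]|\lesssim1+a\,\EE\,\#\{i\le t/a:\ |Y_i|\le1\}.
\end{equation}
Let $\hat P$ be the martingale part of $P$. Cover $[0,t]$ by consecutive windows of length $3n_0$.

Condition on the past at the start of a window. With probability at least $c$, the two particles make just one jump in all during the next $3n_0+1$ units of their own times, and they make it during the first $n_0$ units. This event is independent of the medium. By the bound on the density of a jump, the two particles are then w.o.p.\ at distance at least $\kappa^2$ on the first section $s=i$ lying at least one unit beyond the jump. Lemma~\ref{sep} applies from there. Thus the increment of $\hat P$ over each window has conditional second moment at least $cn_0$. By Lemma~\ref{one}, the oscillation of $\hat P$ in the window is $O(N^8)$ w.o.p.

Put $P_*=t^{1/4}\ge N^9$ and $\Upsilon(P)=(P_*^2+|P|^2)^{1/2}$. This function is convex, and its Hessian is at least $c/P_*$ on $\{|P|\le3P_*\}$. So the conditional mean of $\Upsilon(\hat P)$ never decreases. It increases by at least $cn_0/P_*$ over a window that starts with $|\hat P|\le2P_*$. The total increase is $O(\sqrt t)$, because $\Upsilon$ is $1$-Lipschitz. The expected total length of such windows is therefore $O(P_*\sqrt t)$.

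Consider a unit interval of $\sigma$ in any other window. W.o.p.\ the slope $q-q'$ of $y-y'$ stays there within $O(N^2)$ of a fixed vector of length at least $P_*$. So the interval contains $O(1/(aP_*))$ indices with $|Y_i|\le1$. The right side of \eqref{occ} is thus $O(P_*\sqrt t+t/P_*)=O(t^{3/4})$. \qed

\section{The proof of the density lemma}

We prove Lemma~\ref{dens}. At the cost of a negligible error we may leave the noise inside the slab untruncated. Split this noise at $s=1/a$, and let $H^1,H^2$ be the fields produced by the two halves. Their joint law is unchanged when $H^l$ is shifted in $y$ by $\xi_l\in\R^k$. Let $F(\xi_1,\xi_2)$ be the endpoint on $\Sigma_2$ in the shifted medium, minus $(y+2q,q)$.

It is enough to find constants $r_0,r_2,C$ such that, with probability at least $c$,
\begin{equation}\label{cover}
\|DF\|\le C\ \text{ on }\{|\xi|\le r_2\},\qquad F(\{|\xi|\le r_2\})\supset\{|v|\le r_0\}.
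\end{equation}
Indeed, let $\xi$ be independent and uniform on $\{|\xi|\le r_2\}$. Then $F(\xi)$ has the law of $F(0)$. On the event \eqref{cover}, the area formula bounds its conditional law from below by a multiple of the Lebesgue measure on the ball of radius $r_0$.

For $0\le\sigma\le2$ and $|\tilde y|\le2$ put
\[
B^l(\sigma,\tilde y)=a^{1/2}\int_0^{\sigma/a}H^l(s,\,y+asq+\tilde y)\,ds .
\]
Define $B^0$ in the same way from the fixed part of the noise. It is $O(a^{0.4})$ in $C^3$, because that part of the field meets the range of integration in a set of bounded length. Let
\[
B(\sigma,\tilde y)=B^0(\sigma,\tilde y)+B^1(\sigma,\tilde y-\xi_1)+B^2(\sigma,\tilde y-\xi_2).
\]
Introduce $\tilde y=y(\sigma)-y-\sigma q$ and $\tilde p=q(\sigma)-q+\nabla B(\sigma,\tilde y)$. W.o.p.\ equations \eqref{parax} take the form
\[
\frac{d\tilde y}{d\sigma}=\tilde p-\nabla B,\qquad
\frac{d\tilde p}{d\sigma}=\nabla^2B\,(\tilde p-\nabla B)+O(a^{0.4}),
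\]
with the remainder bounded in $C^1$ as a function of $(\tilde y,\tilde p,\xi)$. No derivative of $B$ in $\sigma$ appears. Near a solution that stays in $\{|\tilde y|<1\}$, the map $F$ therefore depends continuously in $C^1$ on the remainder and on the $B^l\in C([0,2];C^3)$.

W.o.p.\ $B^l$ is within $O(a^{0.4})$, in this space, of the partial sums of the fields $a^{1/2}h_i(y+aiq+\cdot)$ over the $l$-th half of the slab. These fields are i.i.d.\ and square integrable in every Sobolev space of a ball. By Donsker's theorem in Hilbert space \cite{Ku}, the pair $(B^1,B^2)$ converges in law to
\[
\big(\mathcal W(\sigma\wedge1),\ \mathcal W(\sigma)-\mathcal W(\sigma\wedge1)\big),
\]
where $\mathcal W$ is the centred Gaussian field with covariance $(\sigma\wedge\sigma')\Gamma(\tilde y-\tilde y')$.

For every $\lambda$, the function $\lambda\sigma\Gamma(\tilde y)$ belongs to the Cameron--Martin space of $\mathcal W$, and hence to the support of its law. For this function, with the remainder and $B^0$ set to zero, the equation is $\tilde y''=-\lambda\nabla\Gamma(\tilde y-\xi_l)$ on $l-1\le\sigma\le l$. Then $F(0)=0$ and
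\[
DF(0)(\xi_1,\xi_2)=-\frac{\lambda\beta}k\Big(\frac32\xi_1+\frac12\xi_2,\ \xi_1+\xi_2\Big)+O(\lambda^2|\xi|).
\]
This derivative is invertible for a small fixed $\lambda>0$. By the inverse function theorem, \eqref{cover} holds with fixed constants for all $(B^1,B^2)$ in a neighbourhood of this path, once $\delta$ is small. The neighbourhood has positive probability in the limit, and so it has probability at least $c$ for small $\delta$. \qed

\end{document}
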